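\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Ai}{\operatorname{Ai}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}
\title[Crossing the speed of sound]{Cherenkov friction takes a tracer particle strictly below the speed of sound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Hamiltonian system describing a heavy particle in a Bose--Einstein condensate in the mean-field limit, in which the speed of a supersonic particle was conjectured to approach the speed of sound.
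We prove that this never happens for localized initial data and radial interactions with nonvanishing Fourier transform: at every coupling, the particle becomes subsonic in finite time and its velocity has a strictly subsonic limit.
At weak coupling $g$, the crossing occurs at a time of order $g^{-6}$, and the terminal speed lies below the speed of sound by an amount of order $g^4$.
\end{abstract}

\maketitle

\section{Introduction}

A particle that moves through a superfluid faster than sound emits Cherenkov radiation and slows down. This paper is about the speed at which it ends up.

We work with the mean-field model of a heavy tracer particle in a dense, weakly interacting Bose gas introduced in \cite{FGS1}. Let $X_t,v_t\in\R^3$ be the position and velocity of the particle, and let the complex field $\beta_t$ describe the excitations of the condensate. In units in which the mass of the particle and the speed of sound equal $1$, the equations of motion are
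\begin{align}
\label{eq.model} \dot X_t&=v_t,\\
\notag \dot v_t&=g\int_{\R^3}\nabla W(\cdot-X_t)\Re\beta_t,\\
\notag i\dot\beta_t&=-\Delta\beta_t+\Re\beta_t+gW(\cdot-X_t).
\end{align}
Here $W$ is the potential between the particle and an atom of the gas, and $g>0$ is a coupling constant.

Egli, Fr\"ohlich, Gang, Shao and Sigal \cite{EFGSS} showed that \eqref{eq.model} has finite-energy traveling waves $X_t=ut$, $\beta_t=g\gamma_u(\cdot-ut)$ for $|u|\le1$, and generically none for $|u|>1$. They proved that the subsonic waves are asymptotically stable if $W$ is radial and $\hat W$ has no zeros. For an initially supersonic particle, they conjectured that the speed decreases toward the speed of sound and approaches it asymptotically.

We show that, for the potentials of their stability theorem, the particle does slow down but does not stop at the speed of sound. The following are short versions of our results; Section \ref{sec.main} has the complete statements.

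\begin{thm}[Subsonic terminal speed]\label{thm.A0}
Let $W$ be radial, smooth and rapidly decreasing, with $\hat W$ nowhere zero. For every coupling, every initial velocity and every localized initial field, of any size, the limit $v_\infty=\lim_{t\to\infty}v_t$ exists and $|v_\infty|<1$.
\end{thm}

\begin{thm}[Weak coupling]\label{thm.B0}
If moreover $|v_0|>1$, $g$ is small and $\beta_0$ is of order $g$, then the particle crosses the speed of sound at a time comparable to $g^{-6}$, and $1-|v_\infty|$ is comparable to $g^4$.
\end{thm}

Here is a heuristic explanation. The Cherenkov drag at speed $1+\varepsilon$ is of order $g^2\varepsilon^2$. Acting alone, it would give $\varepsilon\approx(g^2t)^{-1}$ and a force of order $g^{-2}t^{-2}$, and the particle would stay supersonic forever. But a nearly sonic particle also has to build up the slowly decaying tail of the sonic traveling wave. This produces a second braking force, of order $g^2t^{-4/3}$, which does not vanish at $\varepsilon=0$. It catches up with the first at $t\approx g^{-6}$, when $\varepsilon\approx g^4$. At that time inertia, drag and memory all have the same size, however small $g$ is. The crossing therefore cannot be treated by perturbation theory, and we use a maximum principle instead.

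The closest earlier work is by Fr\"ohlich and Gang \cite{FG2}. They proved convergence to the speed of sound at weak coupling, for small initial fields, $1.1\le|v_0|\le10$, and potentials $W=(-\Delta)^nW_0$ with $n\ge3/4$. Such potentials have $\int W=0$, which makes the drag dominate at all times. Their introduction leaves room for a smaller terminal speed in general, and our theorems show that some restriction of this kind on $W$ is necessary for their conclusion. L\'eger \cite{Leger} proved convergence of the velocity for arbitrary $v_0$ in dimension five, again at weak coupling and with $\hat W(0)=0$. Subsonic motion at weak coupling is treated in \cite{FG1}, and the ideal gas in \cite{FGS2}. In the physics literature, the stationary drag is computed in \cite{AP}, and the slow growth of the phonon cloud near the speed of sound is discussed in \cite{Suzuki,BJWC}. We borrow three tools from the theory of global attraction to solitons \cite{KS,KK}: the use of the condition $\hat W\ne0$, the passage to nonradiating limit trajectories, and stability by conservation of energy and momentum.

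\subsection{Notations}
We write $\jb x=(1+|x|^2)^{1/2}$ and $y_+=\max(y,0)$. For a vector, $\hat v=v/|v|$; for a function, $\hat W(\xi)=\int\e^{-i\xi\cdot x}W(x)\,dx$. Radial functions are also written as functions of the radius. We use $\ls$ and $\asymp$ for one-sided and two-sided bounds up to constants. These constants may depend on $W$ and the initial data, but not on $g$ unless $g$ is fixed. We put
\[ h(\xi)=|\xi|\jb\xi,\qquad h_v(\xi)=h(\xi)-v\cdot\xi . \]
For real $k$, $h(k)=k\jb k$ denotes the smooth odd extension.

\section{Basic Properties of the Equations of Motion}\label{sec.basic}

Throughout, we assume:
\begin{equation}\label{eq.W}
W\text{ is a real, radial Schwartz function and }\hat W\text{ has no zeros.}
\end{equation}
Since the size of $W$ is arbitrary, we may take $g\in(0,1]$. We call initial data \emph{localized} if
\begin{equation}\label{eq.data}
X_0=0,\quad v_0\in\R^3,\quad \beta_0=g(\gamma_u+\phi),\qquad |u|<1,\quad \phi\in L^1\cap H^1 .
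\end{equation}
No relation between $u$ and $v_0$ is required. As $\gamma_0=-(1-\Delta)^{-1}W$ is a Schwartz function, every $\beta_0\in L^1\cap H^1$ is allowed, in particular $\beta_0=0$.

\subsection{Elimination of the Field}
By \cite[Section 2.2]{EFGSS}, the solution is global and conserves the energy
\[ \tfrac12|v|^2+\tfrac12\|\nabla\beta\|_{L^2}^2+\tfrac12\|\Re\beta\|_{L^2}^2+g\int W(\cdot-X)\Re\beta. \]
Hence $|v_t|\le V$ for some $V\ge2$ independent of $g$.

Let $U$ and $H$ be the multipliers with symbols $|\xi|/\jb\xi$ and $h(\xi)$. As in \cite{GNT,EFGSS}, set $B=U^{-1}\Re\beta+i\Im\beta$. Then $\|\nabla B_t\|_{L^2}$ is bounded, the profile $\gamma_u$ corresponds to $\hat B=-\hat W/h_u$, and
\begin{equation}\label{eq.duhamel}
B_t=\e^{-itH}B_0-ig\int_0^t\e^{-i(t-s)H}W(\cdot-X_s)\,ds .
\end{equation}
Substituting into \eqref{eq.model} gives a closed equation for the particle,
\begin{equation}\label{eq.red}
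\dot v_t=g^2F(t),\qquad F(t)=f(t)+\int_0^t\nabla\Phi(\tau,X_t-X_{t-\tau})\,d\tau .
\end{equation}
Here $f(t)=-g^{-1}\nabla\Re(W*U\e^{-itH}B_0)(X_t)$, and
\begin{equation}\label{eq.Phi}
\Phi(\tau,x)=\int\sin(\tau h(\xi)-\xi\cdot x)\,d\mu(\xi),\qquad d\mu=\frac{|\xi|\,\hat W(\xi)^2}{(2\pi)^3\jb\xi}\,d\xi .
\end{equation}

We need the following dispersive estimate; see \cite[Theorem 2.2]{GNT} and \cite[Appendix B.3]{EFGSS}. If $|\partial^\alpha m(\xi)|\ls_{\alpha,n}|\xi|^{1-|\alpha|}\jb\xi^{-n}$ for all $\alpha$ and $n$, then
\begin{equation}\label{eq.disp}
\sup_x\Big|\int m(\xi)\e^{i(x\cdot\xi-th(\xi))}\,d\xi\Big|\ls\jb t^{-3/2}.
\end{equation}
Since $g^{-1}UB_0$ is the sum of $\Re\phi+iU\Im\phi$ and a function with Fourier transform $-|\xi|\hat W/(\jb\xi h_u)$, it follows that
\begin{equation}\label{eq.f}
|f(t)|+|\dot f(t)|\le N\jb t^{-3/2},
\end{equation}
with $N$ independent of $g$. This is the only use we make of localization.

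\subsection{The Memory Kernel}
Near the sound cone $|x|=\tau$, the kernel $\Phi$ is governed by the Airy function. Define
\[ \kappa=\frac{\hat W(0)^2}{4\pi},\qquad \vartheta(\tau)=\Big(\frac{3\tau}2\Big)^{1/3},\qquad b(z)=\frac d{dz}\big(z\Ai(-z)\big), \]
and let $b_0=b(0)=0.3550\ldots$ and $b_1=b'(0)=0.5176\ldots$. The next two lemmas are proved in Appendix \ref{sec.kernel}.

\begin{lemma}\label{lem.airy}
For $z\ge0$ let $\rho(z)=(\frac23z^{5/4}-b_0-b_1z)_+$ and $b^*(z)=b_0+b_1z+\rho(z)$. Then $|b|<b_0$ on $(-\infty,0)$, $|b|\le b^*$ on $[0,\infty)$, $\rho$ is nondecreasing, and
\[ \int_0^\infty\frac{\rho(z)}{z^3}\,dz<0.27,\qquad \int_0^\infty\frac{b(z)-b_0-b_1z}{z^3}\,dz=-1 . \]
\end{lemma}

\begin{lemma}\label{lem.kernel}
Let $r=|x|\le V\tau$, and let $K$ be either $\partial_r\Phi$ or $-\partial_\tau\Phi$.
\begin{itemize}
\item[(i)] Every derivative $\partial^j$ of order $j\le2$ in $(\tau,x)$ satisfies
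\[ |\partial^j\Phi(\tau,x)|\ls\jb\tau^{-2-j/3}\big(1+\jb\tau^{-1/3}(r-\tau)_+\big)^{(3+2j)/4}\ls\jb\tau^{-3/2}. \]
\item[(ii)] As $\tau\to\infty$, $\tau\vartheta^4K(\tau,\tau+\vartheta z)\to\kappa b(z)$ uniformly for $-\tau/\vartheta\le z\le z_1$, for each fixed $z_1$.
\item[(iii)] There are $L\ge1$ and $c>0$ such that, for $\tau\ge L$, $0\le y\le c\tau^{1/3}$ and $r\le\tau+y$,
\[ |K(\tau,r)|\le K(\tau,\tau+y)-c\tau^{-7/3}\min\{1,\tau^{-1/3}(\tau+y-r)\}. \]
\end{itemize}
\end{lemma}

Differentiating \eqref{eq.red}, we obtain
\begin{equation}\label{eq.diff}
g^{-2}\ddot v_t=\dot f(t)+\nabla\Phi(t,X_t-X_0)+\int_0^t\nabla^2\Phi(\tau,X_t-X_{t-\tau})(v_t-v_{t-\tau})\,d\tau .
\end{equation}
In particular, $|\dot v|+|\ddot v|\ls g^2$ by (i).

\subsection{Friction and Stability}
The force on a particle in uniform motion follows from \eqref{eq.Phi}. Insert a factor $\e^{-\epsilon\tau}$, integrate over $\tau$ and the angles, and let $\epsilon\searrow0$. The result is
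\begin{equation}\label{eq.drag}
\int_0^\infty\nabla\Phi(\tau,\tau v)\,d\tau=-\Gamma(|v|)\hat v,\qquad
\Gamma(s)=\frac1{4\pi s^2}\int_0^{\sqrt{(s^2-1)_+}}k^3\hat W(k)^2\,dk .
\end{equation}
Thus $\Gamma(s)>0$ exactly when $s>1$, and $\Gamma(1+p)\sim\kappa p^2$ as $p\searrow0$.

Let $\alpha(t)=\sup_{[t/2,t]}|\dot v|$. For $\tau\le t/2$ we have $|X_t-X_{t-\tau}-\tau v_t|\le\alpha(t)\tau^2$, so Lemma \ref{lem.kernel}(i) gives
\begin{equation}\label{eq.markov}
|F(t)+\Gamma(|v_t|)\hat v_t|\ls\jb t^{-1/2}+\alpha(t)^{1/4}.
\end{equation}

The following lemma is a form of the energy--momentum argument of \cite{KS}. Its constant does not deteriorate at the speed of sound.

\begin{lemma}\label{lem.passive}
Let $\dot v=g^2F$ on $[t_0,t_1]$, with $|v_{t_0}|\le1$. Put $\tilde X_s=X_s$ for $s\ge t_0$ and $\tilde X_s=X_{t_0}+(s-t_0)v_{t_0}$ for $s<t_0$, and let $\tilde F(t)=\int_{-\infty}^t\nabla\Phi(t-s,X_t-\tilde X_s)\,ds$. Then
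\[ \sup_{[t_0,t_1]}|v_t-v_{t_0}|\le2g^2\int_{t_0}^{t_1}|F-\tilde F|\,dt . \]
\end{lemma}

\begin{proof}
Write $\bar v=v_{t_0}$. Since $h_{\bar v}\ge|\xi|(\jb\xi-1)$, the functions $|\xi|^n/h_{\bar v}$, $n\ge1$, are $\mu$-integrable. Regularizing as in \eqref{eq.drag}, we find $\tilde F(t)=-\int\xi\Re C_t\,d\mu$, where
\[ C_t(\xi)=\lim_{\epsilon\searrow0}\int_{-\infty}^t\e^{\epsilon s}\e^{-i((t-s)h-\xi\cdot(X_t-\tilde X_s))}\,ds . \]
This function satisfies $C_{t_0}=1/(ih_{\bar v})$ and $\dot C=1-ih_{v_t}C$. Hence $Z=C-C_{t_0}$ has the same real part as $C$ and solves $\dot Z=-ih_{v_t}Z+\xi\cdot(v_t-\bar v)/h_{\bar v}$. It follows that
\[ \frac d{dt}\Big(\frac12|v_t-\bar v|^2+\frac{g^2}2\int h_{\bar v}|Z|^2\,d\mu\Big)=g^2(v_t-\bar v)\cdot(F-\tilde F). \]
Both terms in the bracket are nonnegative and vanish at $t_0$. Integrate.
\end{proof}

\section{The Main Results}\label{sec.main}

\subsection{Arbitrary Coupling}
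Our first result has no smallness assumption.

\begin{thm}\label{thm.A}
Assume \eqref{eq.W}. For every solution of \eqref{eq.model} with initial data \eqref{eq.data}, there is $v_\infty\in\R^3$ such that
\[ \lim_{t\to\infty}v_t=v_\infty,\qquad |v_\infty|<1 . \]
\end{thm}

The proof is given in Section \ref{sec.A}.

\begin{remark}
Localization cannot be replaced by finite energy, as the sonic traveling waves show. For them, $|f(t)|\asymp t^{-4/3}$ by Lemma \ref{lem.kernel}(ii), so \eqref{eq.f} fails.
\end{remark}

\begin{remark}\label{rem.zeros}
The absence of zeros of $\hat W$ is needed only to prove that $\dot v_t\to0$. The rest of the proof uses only that $\hat W(0)\ne0$ and that $\hat W$ vanishes on no open set. This holds for every exponentially decaying radial Schwartz function with $\int W\neq0$. Since $\ddot v$ is bounded, convergence of $v_t$ implies $\dot v_t\to0$. So for these potentials, too, no localized solution approaches a sonic inertial motion.
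\end{remark}

\subsection{Weak Coupling}
Our second result determines the order of the crossing time and of the final deficit in speed.

\begin{thm}\label{thm.B}
Assume \eqref{eq.W}, and fix $v_0$, $u$, $\phi$ as in \eqref{eq.data}, with $|v_0|>1$. There are $g_0,c,C>0$ such that the following hold for $0<g\le g_0$.
\begin{itemize}
\item For $0\le t\le cg^{-6}$,
\[ c(1+g^2t)^{-1}\le|v_t|-1\le C(1+g^2t)^{-1}. \]
\item For $t\ge Cg^{-6}$, we have $|v_t|<1$ and $|v_t-v_\infty|\le Cg^4$.
\item The terminal speed satisfies
\[ cg^4\le1-|v_\infty|\le Cg^4 . \]
\end{itemize}
\end{thm}

This is proved in Section \ref{sec.B}. We do not know whether $g^{-4}(1-|v_\infty|)$ has a limit as $g\to0$.

\section{Proof of Theorem \ref{thm.A}}\label{sec.A}

\subsection{Setup and Outline}\label{sec.outline}
We compare the speed with a barrier that reaches $1$ in finite time. Let $\delta>0$ be a small absolute constant, fixed in Section \ref{sec.contact}. For $A\ge1$, put
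\[ T=(A/\delta)^3,\qquad p(t)=A\Big(\frac1t-\frac1T\Big)_+,\qquad \ell(t)=\Big(\frac At+t^{-2/3}\Big)^{-3/2}\le t . \]
The barrier condition is
\begin{equation}\label{eq.barrier}
|v_s|\le1+p(s).
\end{equation}
If it holds on $(0,t]$, then $|X_t-X_{t-\tau}|\le\tau+P(\tau)$, where $P(\tau)=\int_{t-\tau}^tp$. Note that
\begin{equation}\label{eq.P}
0\le P(\tau)-p(t)\tau\le A\Big(\log\frac t{t-\tau}-\frac\tau t\Big).
\end{equation}
For $|x|\le\min\{\tau+P(\tau),V\tau\}$ and $\ell=\ell(t)$, Lemma \ref{lem.kernel}(i) therefore gives
\begin{equation}\label{eq.under}
|\partial^j\Phi(\tau,x)|\ls\jb\tau^{-2-j/3}(1+\tau/\ell)^{(3+2j)/6}\log^2\frac{\e t}{t-\tau},\qquad 0<\tau<t .
\end{equation}
For $|x|\le\min\{1+p(t),V\}\tau$, the same bound holds for all $\tau>0$, without the logarithm. In both cases, if $0<\ell_1\le t/2$, the integral of the bound over $\tau\ge\ell_1$ is
\begin{equation}\label{eq.tail}
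\ls\ell_1^{-1-j/3}+\ell^{-1/2-j/3}\ell_1^{-1/2}.
\end{equation}

The proof rests on three propositions. The first is a maximum principle: a particle that touches the barrier is pushed back, even if its speed is exactly $1$.

\begin{proposition}\label{prop.contact}
There are $\eta,c_0>0$, depending only on $W$ and $V$, with the following property. Let $X$ solve \eqref{eq.red} on $[0,t]$ for some $g\in(0,1]$ and some $f\in C^1$, with $|v|\le V$. Suppose that
\begin{itemize}
\item \eqref{eq.barrier} holds on $(0,t]$, with equality at $t$, and $\ell=\ell(t)\ge1/\eta$;
\item $|\dot v|+\ell^{4/3}(|f|+|\dot f|)\le\eta$ on $[t-1/\eta,t]$.
\end{itemize}
Then $\hat v_t\cdot F(t)\le-c_0\ell^{-4/3}$.
\end{proposition}

The second supplies the hypothesis on the acceleration.

\begin{proposition}\label{prop.relax}
Under the assumptions of Theorem \ref{thm.A}, $\dot v_t\to0$ as $t\to\infty$.
\end{proposition}

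The third prevents the speed from returning to $1$ from below.

\begin{proposition}\label{prop.gap}
There are $\eta_1,c>0$, depending only on $W$, $V$ and $N$, with the following property. Suppose that $A\ge1/\eta_1$, that \eqref{eq.barrier} holds for all $s>0$, that $v_t\to v_\infty$, and that $|v_t-v_\infty|\le\eta_1$ for $t\ge T$. Then $a=1-|v_\infty|$ satisfies
\[ a^{1/2}+g^{-2}a\ge c/A . \]
\end{proposition}

These are proved in Sections \ref{sec.contact}--\ref{sec.gap}. We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm.A}]
By Proposition \ref{prop.relax} and \eqref{eq.markov}, $\Gamma(|v_t|)\to0$, so $\limsup|v_t|\le1$. We claim that for all large $A$ we have $|v_t|<1+p(t)$ for every $t>0$.

Otherwise, let $t$ be the first time of equality. Since $p(t)\le V$, we have $t\to\infty$ as $A\to\infty$. Hence $p(t)=|v_t|-1\to0$ and $A/t\le p(t)+A/T\to0$, so $\ell(t)\to\infty$. By \eqref{eq.f} and $\ell\le t$, Proposition \ref{prop.contact} applies. As $t$ is the first contact time and $p'\ge-A/t^2$,
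\begin{equation}\label{eq.contra}
-\frac A{t^2}\le\frac{d|v_t|}{dt}\le-c_0g^2\frac{A^2}{t^2}.
\end{equation}
This is false when $c_0g^2A>1$, which proves the claim. In particular, $|v_t|<1$ for $t\ge T$.

Fix such an $A$ and apply Lemma \ref{lem.passive} on $[t_0,\infty)$, with $t_0\to\infty$. We have
\begin{equation}\label{eq.FF}
F-\tilde F=f(t)+\int_0^{t_0}\nabla\Phi(t-s,X_t-X_s)\,ds-\int_{-\infty}^{t_0}\nabla\Phi(t-s,X_t-\tilde X_s)\,ds .
\end{equation}
The term $f$ and the part $s<T$ of the first integral contribute $O(t_0^{-1/2})$ to $\int_{t_0}^\infty|F-\tilde F|$. Everywhere else both kernels are $O(\jb{t-s}^{-7/3})$, which is integrable on the quadrant $s<t_0<t$. For fixed $t-t_0$ and $t_0-s$, their difference tends to zero, because $\dot v\to0$. By dominated convergence, $\sup_{t\ge t_0}|v_t-v_{t_0}|\to0$, so $v_\infty$ exists.

Finally, the hypotheses of Proposition \ref{prop.gap} hold once $A$ is large enough. Therefore $|v_\infty|<1$.
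\end{proof}

\subsection{The Force at the Barrier}\label{sec.contact}
To control the recent past of the particle, we use a Liouville theorem for the equation linearized at sonic motion. It is proved in Appendix \ref{sec.liouville}.

\begin{lemma}\label{lem.liouville}
Let $g\in[0,1]$, and let $M(\tau)$ be a diagonal entry of the diagonal matrix $\nabla^2\Phi(\tau,\tau e_3)$. Suppose that $q$ is continuous on $(-\infty,0]$, that $\int_{-\tau}^0|q|\ls\tau^{5/3}$ for $\tau\ge1$, and that
\[ q''(s)=g^2\int_0^\infty M(\tau)\big(q(s)-q(s-\tau)\big)\,d\tau,\qquad s<0 . \]
Then $q$ is constant.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop.contact}]
Consider any sequence of examples with $\eta\to0$. We suppress the index, and all limits refer to this sequence. It suffices to show that $\limsup\ell^{4/3}\hat v_t\cdot F(t)<0$ along a subsequence.

Write $p=p(t)\to0$, $K=\partial_r\Phi$, and $X_t-X_{t-\tau}=r(\tau)n(\tau)$ with $|n|=1$. By \eqref{eq.barrier} and the triangle inequality, the defect
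\[ D(\tau)=\tau+P(\tau)-r(\tau) \]
is nonnegative and nondecreasing. Let $K^*(\tau)$ be the supremum of $|K(\tau,r)|$ over $r\le\min\{\tau+P(\tau),V\tau\}$.

For $\tau\le t/2$ we have $P(\tau)\le2\ell^{-2/3}\tau$. Hence, for a small fixed $c_1$, Lemma \ref{lem.kernel}(iii) applies with $y=P(\tau)$ when $L\le\tau\le c_1\ell$, and on this range $K^*=K(\tau,\tau+P)$. Subtracting \eqref{eq.drag} at speed $1+p$, we get
\begin{equation}\label{eq.split}
\hat v_t\cdot F(t)\le|f(t)|+\mc I+\mc S-cG,
\end{equation}
where
\begin{align*}
\mc I&=-\Gamma(1+p)+\int_L^\infty\big[\mathbf 1_{\tau<t}K^*(\tau)-K(\tau,(1+p)\tau)\big]d\tau,\\
\mc S&=\int_0^L\big[\hat v_t\cdot\nabla\Phi(\tau,X_t-X_{t-\tau})-K(\tau,(1+p)\tau)\big]d\tau,\\
G&=\int_L^{c_1\ell}\tau^{-7/3}\min\{1,\tau^{-1/3}D(\tau)\}\,d\tau .
\end{align*}
We will show that $\mc I\le-c\ell^{-4/3}$ and $\mc S=o(G+\ell^{-4/3})$. By \eqref{eq.split}, this proves the proposition.

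\medskip\noindent\emph{Step 1. Reduction of $\mc I$ to an Airy integral.}
We claim that $\mc I\le\mc I_0+o(\ell^{-4/3})$, where
\[ \mc I_0=-\kappa p^2+\kappa\int_0^\infty\frac{\mathbf 1_{\tau<t}\,b^*(P(\tau)/\vartheta)-b(p\tau/\vartheta)}{\tau\vartheta^4}\,d\tau . \]
Fix a small $\epsilon>0$. For $\tau\le\epsilon\ell$, \eqref{eq.P} gives $P-p\tau\ls\ell^{-5/3}\tau^2$. By \eqref{eq.under} with $j=2$, and since $b(z)=b_0+b_1z+O(z^3)$, this range contributes $O(\epsilon^{1/3}\ell^{-4/3})$ to both $\mc I$ and $\mc I_0$. By \eqref{eq.under} and $b^*(z)\ls\jb z^{5/4}$, the ranges $\tau\ge\ell/\epsilon$ and $(1-\epsilon)t<\tau<t$ contribute $O(\epsilon^{1/2}\ell^{-4/3})$. On the remaining range $P/\vartheta$ and $p\tau/\vartheta$ are bounded, so we may apply Lemma \ref{lem.kernel}(ii), together with the bound $|b(z')|\le b^*(z)$ for $z'\le z$ and $z\ge0$. Letting $\epsilon\to0$ proves the claim.

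\medskip\noindent\emph{Step 2. The Airy integral is negative.}
Put $\lambda=A/\vartheta(t)$ and $\lambda'=pt/\vartheta(t)$. The choice of $T$ gives $\lambda-\delta\le\lambda'\le\lambda$. Substituting $\tau=ty$, we find $\mc I_0=\kappa\vartheta(t)^{-4}\Lambda$, where
\[ \Lambda=-\frac94\lambda'^2+\int_0^\infty y^{-7/3}\big[\mathbf 1_{y<1}b^*(z(y))-b(\lambda'y^{2/3})\big]dy . \]
By \eqref{eq.P}, the function $z(y)=P(ty)/\vartheta(ty)$ obeys
\[ z(y)\le\lambda'y^{2/3}+\lambda\sum_{n\ge2}\frac{y^{n-1/3}}n\le\bar z(y):=\lambda y^{-1/3}\log\frac1{1-y}. \]
The last identity in Lemma \ref{lem.airy} shows that the nonlinear part of $b$ contributes $+\frac32\lambda'^2$ to $\Lambda$. Hence
\[ \Lambda\le-\frac34\lambda'^2-\frac34b_0-\frac32b_1\lambda'+b_1\lambda\sum_{n\ge2}\frac1{n(n-5/3)}+\int_0^1y^{-7/3}\rho(\bar z(y))\,dy . \]
The sum is at most $\frac32+\sum_{n\ge3}\frac1{n(n-2)}=\frac94$. The function $\bar z$ is increasing, and the inequality $\log\frac1{1-y}\le y/\sqrt{1-y}$ yields
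\[ \int_y^1s^{-7/3}\,ds\le y^{-4/3}(1-y)\le\lambda^2/\bar z(y)^2 . \]
By Fubini's theorem, the last integral in the bound for $\Lambda$ is thus at most
\[ \lambda^2\int z^{-2}\,d\rho(z)=2\lambda^2\int z^{-3}\rho\,dz\le0.54\lambda^2. \]
Altogether,
\[ \Lambda\le-0.266+0.389\lambda-0.21\lambda^2+2\delta(1+\lambda). \]
Since $0.389^2<4\cdot0.266\cdot0.21$, we can fix $\delta$ so that $\Lambda\le-c(1+\lambda)^2$ for all $\lambda\ge0$. As $\vartheta(t)^{-4}(1+\lambda)^2\asymp\ell^{-4/3}$, we obtain $\mc I\le-c\ell^{-4/3}$.

\medskip\noindent\emph{Step 3. Averaged bounds on the velocity.}
For fixed $\tau$ we have $D(\tau)\to0$. Hence $\sigma:=G+\ell^{-4/3}\to0$. Since $D$ is monotone,
\[ \sigma\gtrsim\tau^{-4/3}\min\{1,\tau^{-1/3}D(\tau)\},\qquad L\le\tau\le c_1\ell/2. \]
Let $\ell_1=c_2\sigma^{-3/4}$, with $c_2$ small. For $\tau\le2\ell_1$ the minimum cannot be $1$, so
\[ D(\tau)\ls\sigma\tau^{5/3},\qquad 1\le\tau\le2\ell_1 . \]

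If $|v|\le s\le2$ and $|n|=1$, then $|v-sn|^2\le4(s-v\cdot n)$. Therefore
\[ \int_{t-\tau}^t|v_s-(1+p(s))n(\tau)|^2\,ds\le4D(\tau). \]
Comparing two such bounds gives $|n(\tau)-n(\tau')|^2\ls\sigma\tau^{2/3}$ for $1\le\tau\le\tau'\le\min\{2\tau,2\ell_1\}$. Rotate so that $n(1)=e:=e_3$. Summing over dyadic scales, we get $|n(\tau)-e|^2\ls\sigma\tau^{2/3}$, and so
\[ \int_{t-\tau}^t(1+p(s)-e\cdot v_s)\,ds=D(\tau)+r(\tau)(1-e\cdot n(\tau))\ls\sigma\tau^{5/3}. \]
The integrand is nonnegative, and $P(\tau)-p\tau\ls\sigma\tau^{5/3}$. Thus $w(s)=v_{t+s}-(1+p)e$ satisfies
\begin{equation}\label{eq.w}
\int_{-\tau}^0\big(|e\cdot w|+|w|^2\big)\,ds\ls\sigma\tau^{5/3},\qquad1\le\tau\le2\ell_1 .
\end{equation}

\medskip\noindent\emph{Step 4. Pointwise bounds.}
We now show that, locally uniformly on $(-\infty,0]$,
\begin{equation}\label{eq.wsmall}
w=o(\sigma^{1/2}),\qquad e\cdot w=o(\sigma).
\end{equation}
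Use \eqref{eq.diff} at time $t+s$, with $s$ in a bounded interval. Its first two terms are $o(\sigma)$. By \eqref{eq.tail}, the range $\tau\ge\ell_1$ contributes $O(\ell_1^{-5/3})=o(\sigma)$. Therefore
\begin{equation}\label{eq.weq}
w''(s)=g^2\int_0^{\ell_1}M_s(\tau)\big(w(s)-w(s-\tau)\big)\,d\tau+o(\sigma),
\end{equation}
where $M_s(\tau)=\nabla^2\Phi(\tau,X_{t+s}-X_{t+s-\tau})$. This matrix is $O(\jb\tau^{-8/3})$ by \eqref{eq.under}, and it tends pointwise to $\nabla^2\Phi(\tau,\tau e)$.

Let $q=\sigma^{-1/2}w$. By \eqref{eq.w} and \eqref{eq.weq}, both $q$ and $q''$ are bounded in $L^1$ on bounded intervals. Along a subsequence, $g$ converges and $q$ converges locally uniformly. By \eqref{eq.w}, the range $\tau\ge\tau_1$ contributes $O(1/\tau_1)$ to the equation for $q$. So each component of the limit satisfies the hypotheses of Lemma \ref{lem.liouville}, and the limit is constant. It is zero, because $\int_{-1}^0w=(r(1)-1-p)e=O(\sigma)$.

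Next let $q=\sigma^{-1}e\cdot w$. As $\Phi$ is radial, the entries of $M_s(\tau)$ coupling $e$ to $e^\perp$ are bounded by $C\jb\tau^{-8/3}\tau^{-1}\int_{s-\tau}^s|w|$. Their contribution to the equation for $q$ is $o(1)$ on $\tau\le\tau_1$, by what we just proved. On $\tau\ge\tau_1$ it is $O(1/\tau_1)$, by \eqref{eq.w} and the Cauchy--Schwarz inequality on dyadic intervals. So this contribution tends to zero, and as before $q$ converges to a constant along a subsequence. Since $|v_t|=1+p$, we have $2(1+p)\,e\cdot w(0)=-|w(0)|^2=o(\sigma)$. The constant is therefore zero, and \eqref{eq.wsmall} follows.

Finally, expand $(n,x)\mapsto n\cdot\nabla\Phi(\tau,x)$ around $(e,(1+p)\tau e)$. By symmetry about the axis $e$, the linear terms involve only components along $e$. Also $\hat v_t-e=O(|w(0)|)$ and $e\cdot\hat v_t-1=O(|w(0)|^2)$. Hence
\[ |\mc S|\ls\sup_{[-L,0]}\big(|e\cdot w|+|w|^2\big)=o(\sigma).\qedhere \]
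\end{proof}

\subsection{Decay of the Acceleration}\label{sec.relax}
Call a velocity $v:\R\to\R^3$, with path $X_s=\int_0^sv$, \emph{nonradiating} if
\begin{equation}\label{eq.nonrad}
\int_\R\int_{\R^3}\psi(\xi)\e^{i(sh(\xi)-\xi\cdot X_s)}\,d\xi\,ds=0\qquad\text{for all }\psi\in C_c^\infty(\R^3\setminus\{0\}).
\end{equation}
The $s$-integral converges by \eqref{eq.disp}. The next lemma is proved in Appendix \ref{sec.rigid}.

\begin{lemma}\label{lem.rigid}
Let $\Omega$ be a nonempty, translation-invariant set of uniformly bounded and uniformly Lipschitz nonradiating velocities, closed under locally uniform convergence. Then $\Omega$ contains a constant function.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop.relax}]
Here $g$ is fixed. Let $\Omega$ be the set of locally uniform limits of $v_{t_n+\cdot}$, $t_n\to\infty$. The derivatives converge too, since $\ddot v$ is bounded. Every element of $\Omega$ solves \eqref{eq.red} on $\R$, with $f=0$ and the integral taken over all $\tau>0$.

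The elements of $\Omega$ are nonradiating. Indeed, by \eqref{eq.duhamel}, the energy bound and $\hat W\ne0$, the functions $\int_0^t\e^{i(sh-\xi\cdot X_s)}ds$ are bounded in $L^2_{\rm loc}(\R^3\setminus\{0\})$. By \eqref{eq.disp} they converge weakly, to $Z$ say, as $t\to\infty$. For the limit of $v_{t_n+\cdot}$, the left side of \eqref{eq.nonrad} equals
\[ \lim_n\int\psi Z\,\e^{-i(t_nh-\xi\cdot X_{t_n})}\,d\xi . \]
This is zero, by \eqref{eq.disp} and approximation of $\psi Z$ in $L^1$ by test functions.

Suppose that $\limsup|\dot v_t|>\epsilon>0$; we may take $\epsilon$ as small as we like. By Lemma \ref{lem.rigid}, there are arbitrarily long and late intervals on which $|\dot v|<\epsilon$. Following each of them up to the next time at which $|\dot v|=\epsilon$, we obtain $\bar v\in\Omega$ with
\[ |\dot{\bar v}|\le\epsilon\ \text{ on }(-\infty,0],\qquad|\dot{\bar v}_0|=\epsilon . \]

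We claim that $|\bar v|\le1$ on $(-\infty,0]$. Otherwise its supremum there is $1+\bar p>1$. By \eqref{eq.markov}, $\Gamma(1+\bar p)\ls\epsilon^{1/4}$, so $\bar p$ is small. A limit of translates of $\bar v$ gives $v^*\in\Omega$ with $|\dot v^*|\le\epsilon$ and $|v^*|\le|v^*_0|=1+\bar p$ on $(-\infty,0]$. For large $t$, choose $A$ with $p(t)=\bar p$; then $\ell(t)\to\bar p^{-3/2}$ as $t\to\infty$. The function $s\mapsto v^*_{s-t}$ satisfies \eqref{eq.barrier} on $(0,t]$, and it solves \eqref{eq.red} with $|f(s)|+|\dot f(s)|\ls\jb s^{-1/2}$. Proposition \ref{prop.contact} shows that $|v^*|$ has negative derivative at $0$. This contradicts the maximality of $|v_0^*|$ and proves the claim.

Now apply Lemma \ref{lem.rigid} to the set of limits of translates of $\bar v$ toward $-\infty$. We get $t_n\to-\infty$ such that $\bar v_{t_n+\cdot}$ tends to a constant. Apply Lemma \ref{lem.passive} on $[t_n,0]$. The kernels in $F-\tilde F$ are $O(\jb{t-s}^{-7/3})$, so dominated convergence, as after \eqref{eq.FF}, gives $\sup_{[t_n,0]}|\bar v-\bar v_{t_n}|\to0$. Thus $\bar v$ is constant on $(-\infty,0]$, which contradicts $|\dot{\bar v}_0|=\epsilon$.
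\end{proof}

\subsection{The Terminal Speed}\label{sec.gap}

\begin{proof}[Proof of Proposition \ref{prop.gap}]
We may assume $a\le\eta_1$. The idea is to integrate the energy balance against an increasing weight.

\medskip\noindent\emph{Step 1. A weighted energy inequality.}
Let $K=-\partial_\tau\Phi$. The function $I(t)=\int_0^t\Phi(t-s,X_t-X_s)\,ds$ tends to $I_\infty=\int_0^\infty\Phi(\tau,\tau v_\infty)\,d\tau$. Put
\[ Q(t)=\frac{|v_t|^2-|v_\infty|^2}{2g^2}-I(t)+I_\infty . \]
Then $Q(t)\to0$, and $Q\le g^{-2}a+|I-I_\infty|$ for $t\ge T$. By \eqref{eq.red} and $\Phi(0,\cdot)=0$,
\begin{equation}\label{eq.Q}
Q'(t)=v_t\cdot f(t)+\int_0^tK(t-s,X_t-X_s)\,ds .
\end{equation}

Let $S$ be a large multiple of $T$, fixed below, and set
\[ \chi(t)=\min\{1,(t-2T)_+/S\},\qquad\omega(t,s)=\chi(t)\big(\chi(t)-\chi(s)\big). \]
Note that $\omega\ge0$ for $s<t$. Multiply \eqref{eq.Q} by $\chi(t)^2=\chi(t)\chi(s)+\omega(t,s)$ and integrate over $[0,t_1]$. By \eqref{eq.Phi}, the term with $\chi(t)\chi(s)$ equals
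\[ -\frac12\int\Big|\int_0^{t_1}\chi(s)\e^{-i((t_1-s)h-\xi\cdot(X_{t_1}-X_s))}\,ds\Big|^2h\,d\mu . \]
As $t_1\to\infty$, the inner integral tends to $1/(ih_{v_\infty})$ as a distribution on $\R^3\setminus\{0\}$, by \eqref{eq.disp}. By weak lower semicontinuity, the upper limit of this term is at most $-E(|v_\infty|)$, where
\[ E(|v|)=\frac12\int\frac h{h_v^2}\,d\mu=\frac1{4\pi^2}\int_0^\infty\frac{k^2\hat W(k)^2}{k^2+1-|v|^2}\,dk . \]
This formula gives $E(1)-E(|v_\infty|)\ls a^{1/2}$. Integrating by parts on the left of \eqref{eq.Q} and using \eqref{eq.f}, we conclude that
\begin{multline}\label{eq.weighted}
E(1)\le g^{-2}a+C(a^{1/2}+S^{-1/2})+\int(\chi^2)'|I-I_\infty|\,dt\\
+\iint_{0<s<t}\omega(t,s)K(t-s,X_t-X_s)\,ds\,dt .
\end{multline}

\medskip\noindent\emph{Step 2. Comparison with sonic motion.}
For $t-\tau\ge T$, put
\[ D(t,\tau)=\tau-|X_t-X_{t-\tau}|\in[0,2\eta_1\tau],\qquad d(t,\tau)=\min\{1,\jb\tau^{-1/3}D(t,\tau)\}. \]
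For $s<T$ and $t\ge2T$, Lemma \ref{lem.kernel}(i) and \eqref{eq.barrier} give
\begin{equation}\label{eq.early}
|\partial^j\Phi(t-s,X_t-X_s)|\ls t^{-2-j/3}\log^2(\e T/s).
\end{equation}
Hence the last term of \eqref{eq.weighted} is $\mc J+\mc R+O(TS^{-4/3})$, where, with $\tau=t-s$,
\[ \mc J=\iint_{0<s<t}\omega K(\tau,\tau),\qquad\mc R=\iint_{T<s<t}\omega\big[K(\tau,\tau-D(t,\tau))-K(\tau,\tau)\big]. \]

We compute $\mc J$. Regularizing as in \eqref{eq.drag} shows that $\frac12\int_0^\infty\tau K(\tau,\tau)\,d\tau=E(1)$. Moreover,
\[ \int_\R\omega(t,t-\tau)\,dt=\frac\tau2+\frac12\int_\R(\chi(t)-\chi(t-\tau))^2\,dt=\frac\tau2+\frac S2\,m(\tau/S), \]
where $m(y)=y^2-y^3/3$ for $y\le1$ and $m(y)=y-1/3$ for $y\ge1$. Removing the region $s<0$, on which $\omega=\chi(t)^2$, we get
\[ \mc J=E(1)+\frac S2\int_0^\infty m(\tau/S)K(\tau,\tau)\,d\tau-\int\chi(t)^2\int_t^\infty K(\tau,\tau)\,d\tau\,dt . \]
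By Lemma \ref{lem.kernel}(ii), $K(\tau,\tau)\sim\kappa'\tau^{-7/3}$ with $\kappa'>0$. We have
\[ \frac12\int_0^\infty m(y)y^{-7/3}\,dy=\frac{81}{40},\qquad\frac34\int_0^\infty\min(y,1)^2y^{-4/3}\,dy=\frac{108}{40}. \]
Thus $\mc J=E(1)-(\frac{27}{40}+o(1))\kappa'S^{-1/3}$ as $S/T\to\infty$, uniformly in $T\ge1$. Fix the ratio $S/T$ so large that this gain dominates the error $O(TS^{-4/3})$. Then \eqref{eq.weighted} becomes
\begin{equation}\label{eq.almost}
cS^{-1/3}\le g^{-2}a+C(a^{1/2}+S^{-1/2})+\mc E,\qquad\mc E=\mc R+\int(\chi^2)'|I-I_\infty|\,dt .
\end{equation}
It remains to show that $\mc E\le C(a+S^{-1/2})$. Since $S\asymp A^3$ is large, the proposition then follows from \eqref{eq.almost}.

\medskip\noindent\emph{Step 3. The remainder.}
We may assume $\sqrt S\le T$. Compare both $I(t)$ and $I_\infty$ with $\int_0^\infty\Phi(\tau,\tau)\,d\tau$, using Lemma \ref{lem.kernel}(i) and \eqref{eq.early}. For $t\ge2T$ this gives
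\[ |I(t)-I_\infty|\ls a+S^{-1/2}+\int_0^{\sqrt S}\jb\tau^{-2}d(t,\tau)\,d\tau . \]
The bracket in $\mc R$ is at most $Cd$ for $\tau\le L$. By Lemma \ref{lem.kernel}(iii), it is at most $-c\tau^{-7/3}d$ for $\tau\ge L$. We discard the range $\tau>\sqrt S$. On the rest we replace $\omega(t,t-\tau)$ by $\tau\chi\chi'(t)$; the difference has $L^1(dt)$-norm at most $\tau^2/S$, so the error is $O(S^{-2/3})$. Writing $\bar d(\tau)=\int\chi\chi'(t)d(t,\tau)\,dt$, and defining $\bar D$ likewise, we obtain
\begin{equation}\label{eq.E}
\mc E\le C\int_0^{\sqrt S}\jb\tau^{-2}\bar d\,d\tau-c\int_L^{\sqrt S}\tau^{-4/3}\bar d\,d\tau+C(a+S^{-1/2}).
\end{equation}

Choose $L_1\ge L$ so large that half of the negative term absorbs the part $\tau\ge L_1$ of the first integral. By the triangle inequality,
\[ D(t,\tau+\tau')\ge D(t,\tau)+D(t-\tau,\tau'). \]
In particular $D$ is nondecreasing in $\tau$, and the part $\tau\le L_1$ is at most $C'\bar D(L_1)$.

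Let $L_2>L_1$, and take $\eta_1$ so small that $2\eta_1L_2\le1$ and $L_2\le\sqrt S$. Then $\bar d=\jb\tau^{-1/3}\bar D$ on $[L_1,L_2]$. The function $\chi\chi'$ has total variation $2/S$, so superadditivity gives
\[ \bar D(\tau)\ge\frac\tau{2L_1}\bar D(L_1)-\frac{C(L_2)}S,\qquad L_1\le\tau\le L_2 . \]
The other half of the negative term in \eqref{eq.E} is therefore at most
\[ -c'\bar D(L_1)\int_{L_1}^{L_2}\tau^{-2/3}\,d\tau+O(1/S), \]
with $c'$ independent of $L_2$. For $L_2$ large, this absorbs $C'\bar D(L_1)$.
\end{proof}

\section{Proof of Theorem \ref{thm.B}}\label{sec.B}

\subsection{Setup and Outline}
The constants in Propositions \ref{prop.contact} and \ref{prop.gap} do not depend on $g$. We first show that the barrier holds with $A\asymp g^{-2}$. We then bound the acceleration up to time $T\asymp g^{-6}$, and use Lemma \ref{lem.passive} afterwards. Throughout, $g$ is small.

Since $|\dot v|\ls g^2$, \eqref{eq.markov} gives, wherever $v_t\neq0$,
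\begin{equation}\label{eq.slow}
g^{-2}\frac{d|v_t|}{dt}=-\Gamma(|v_t|)+O(g^{1/2}+\jb t^{-1/2}).
\end{equation}
By Gronwall's inequality, $|v_{s/g^2}|$ converges as $g\to0$, uniformly for bounded $s$, to the solution of $y'=-\Gamma(y)$, $y(0)=|v_0|$. This solution stays above $1$ and tends to $1$. Also, by \eqref{eq.slow}, the speed cannot cross the level $1+\eta/2$ upward at late times. Hence there is $s_1$ such that $|v_t|\le1+\eta/2$ for $t\ge s_1g^{-2}$. Here $\eta\le1$ is the constant of Proposition \ref{prop.contact}.

Fix $A=A_0g^{-2}$ with $A_0>\max\{1/c_0,2Vs_1\}$, so that $T\asymp g^{-6}$. A first contact with the barrier could only occur at a time $t\ge s_1g^{-2}$. There $A/t\le\eta/2+A/T$, so Proposition \ref{prop.contact} applies and \eqref{eq.contra} gives a contradiction. Thus
\begin{equation}\label{eq.upper}
|v_t|<1+p(t)\qquad\text{for all }t>0 .
\end{equation}
This proves the upper bound in the first assertion, and that $|v_t|<1$ for $t\ge T$.

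\subsection{The Supersonic Stage}
We refine \eqref{eq.markov}. For $\tau\le\ell_1\le t/2$, compare $X_t-X_{t-\tau}$ with $\tau v_t$. The segment between these points lies in the ball on which \eqref{eq.under} holds. For $\tau\ge\ell_1$ use \eqref{eq.tail}. With \eqref{eq.f}, this gives
\begin{equation}\label{eq.refined}
|F(t)+\Gamma(|v_t|)\hat v_t|\ls\alpha(t)\ell_1^{1/3}(1+\ell_1/\ell)^{7/6}+\ell_1^{-4/3}+\ell^{-5/6}\ell_1^{-1/2}.
\end{equation}

For $A\le t\le T$ we have $\ell\asymp(g^2t)^{3/2}$ and $g^2\ell^{1/3}\asymp(g^6t)^{1/2}\ls1$. Moreover, $\Gamma(|v_t|)\ls(g^2t)^{-2}$ by \eqref{eq.upper}. Taking for $\ell_1$ a small fixed multiple of $\ell$, we obtain
\[ |\dot v_t|\le\tfrac18\alpha(t)+Cg^{-2}t^{-2}. \]
For $t\le A$ we have $t^2|\dot v_t|\ls g^{-2}$ directly. Hence $M=\sup_{t\le T}t^2|\dot v_t|$ satisfies $M\le M/2+Cg^{-2}$, that is,
\begin{equation}\label{eq.acc}
|\dot v_t|\ls g^{-2}t^{-2},\qquad0<t\le T .
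\end{equation}

Now let $A\le t\le c_*g^{-6}$, with $c_*$ small, and take $\ell_1=(g^6t)^{-1/4}\ell$ in \eqref{eq.refined}. This is allowed, as $\ell_1/t\asymp(g^6t)^{1/4}$. Using \eqref{eq.acc}, we find
\[ \frac{d|v_t|}{dt}\ge-Cg^2(|v_t|-1)_+^2-Cc_*^{1/8}g^{-2}t^{-2}. \]
By the convergence to $y$, the number $|v_t|-1$ is bounded below on $[0,A]$ by a positive constant. Choose $a_0>0$ so small that $|v_A|-1>a_0/(g^2A)$ and $Ca_0<1/2$. Then choose $c_*$ with $Cc_*^{1/8}<a_0/2$. At a first time with $|v_t|-1=a_0/(g^2t)$, the derivative of $|v_t|$ would exceed that of $a_0/(g^2t)$, which is impossible. This proves the lower bound in the first assertion.

\subsection{Completion of the Proof}
The particle is supersonic at time $c_*g^{-6}$. So \eqref{eq.upper} and \eqref{eq.acc} give $0<1-|v_T|\ls g^4$.

Apply Lemma \ref{lem.passive} with $t_0=T$, and estimate $\int_T^\infty|F-\tilde F|$ from \eqref{eq.FF}. The term $f$ contributes $O(T^{-1/2})$. For $s<T/2$, the two kernels are $O((t-s)^{-7/3})$, with an additional factor $\log^2(\e T/s)$ in the first one. They contribute $O(T^{-1/3})$.

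For $T/2\le s\le T\le t$, both $X_t-X_s$ and $X_t-\tilde X_s$ have length at most $t-s+C(t-s)^{1/3}$. By \eqref{eq.acc} they differ by $O(g^{10}(T-s)^2)$. By Lemma \ref{lem.kernel}(i), this range contributes at most
\[ C\int_{T/2}^T\int_T^\infty g^{10}(T-s)^2(t-s)^{-8/3}\,dt\,ds\ls g^{10}T^{4/3}. \]
All three contributions are $O(g^2)$. Hence $|v_t-v_T|\ls g^4$ for $t\ge T$. This proves the second assertion, and shows that $a=1-|v_\infty|\ls g^4$.

Proposition \ref{prop.gap} now applies and gives $a^{1/2}+g^{-2}a\gtrsim g^2$. Therefore $a\gtrsim g^4$, and Theorem \ref{thm.B} is proved.

\appendix

\section{Kernel Estimates}\label{sec.kernel}

\subsection{Proof of Lemma \ref{lem.airy}}
Let $\mc A(z)=\Ai(-z)$, so that $\mc A''=-z\mc A$ and $b=\mc A+z\mc A'$. We use the power series and asymptotics of $\Ai$, and the value $\int_0^\infty\mc A=2/3$; see \cite[Chapter 9]{NIST}.

For $y>0$ we have $b(-y)=\Ai(y)+y\Ai'(y)$. Since $\Ai$ is positive, decreasing and convex on $[0,\infty)$, we get $-b_0<2\Ai(y)-b_0\le b(-y)<b_0$.

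For $0\le z\le3/2$, use the alternating series
\[ b(z)=b_0\big(1-\tfrac23z^3+\tfrac7{180}z^6-\cdots\big)+b_1\big(z-\tfrac5{24}z^4+\tfrac1{126}z^7-\cdots\big). \]
They give $b_0(1-\frac32z)\le b_0(1-\frac23z^3)\le b(z)\le b_0+b_1z$. Hence $|b|\le b_0+b_1z$ on this interval.

For $z\ge3/2$, consider
\[ \mc V(z)=z^{-5/2}\big[(z\mc A'+\tfrac14\mc A)^2+(z^3+\tfrac5{16})\mc A^2\big]. \]
Direct differentiation gives $\mc V'=-\frac{15}{16}z^{-7/2}\mc A^2\ge-\frac{15}{16}z^{-4}\mc V$. Also $\mc V(z)\to1/\pi$ as $z\to\infty$. Thus $\mc V\le\pi^{-1}\exp(\frac5{16}z^{-3})$, and by the Cauchy--Schwarz inequality,
\[ b^2\le z^{5/2}\mc V\,\big(1+\tfrac9{16}z^{-3}\big)\le\pi^{-1}\e^{7/27}z^{5/2}<\tfrac49z^{5/2}. \]
This proves $|b|\le b^*$.

The convex function $\frac23z^{5/4}-b_0-b_1z$ is negative at $0$ and at $1.5$, and positive at $1.6$. So it has a single zero $z_*\in(1.5,1.6)$, $\rho$ is nondecreasing, and
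\[ \int_0^\infty z^{-3}\rho\,dz=\frac89z_*^{-3/4}-\frac{b_0}{2z_*^2}-\frac{b_1}{z_*}<0.656-0.069-0.323<0.27 . \]
Finally, $z^{-3}b=-\big(\frac12z^{-2}\mc A+\frac32z^{-1}\mc A'\big)'-\frac32\mc A$. Therefore
\[ \int_\epsilon^\infty z^{-3}b\,dz=\frac{b_0}{2\epsilon^2}+\frac{b_1}\epsilon-1+o(1)\qquad(\epsilon\searrow0), \]
which is the last identity. \qed

\subsection{Proof of Lemma \ref{lem.kernel}}
Let $a$ be a Schwartz function on $\R$ with $a(k)=a_0k^m+O(k^{m+1})$ at $0$, where $m\ge1$. For $\tau\ge1$ and $|r|\le V\tau$, set
\[ J_a(\tau,r)=\int_\R a(k)\e^{i(\tau h(k)-rk)}\,dk,\qquad z=(r-\tau)/\vartheta . \]
We claim that $\vartheta^{m+1}J_a$ is $O(\jb z^{(2m-1)/4})$ for $z\ge0$ and $O(\jb z^{-n})$, for every $n$, for $z\le0$. We also claim that, locally uniformly in $z$,
\begin{equation}\label{eq.J}
\vartheta^{m+1}J_a\to2\pi a_0(i\partial_z)^m\mc A(z)\qquad(\tau\to\infty).
\end{equation}

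The region $h'(k)\ge2V$ contributes $O(\tau^{-n})$ for every $n$, so we may assume that $a$ has compact support. After replacing $k$ by $k/\vartheta$,
\[ \vartheta^{m+1}J_a=\int a_\tau(k)\e^{i(\psi_\tau(k)-zk)}\,dk, \]
where $a_\tau\to a_0k^m$ and $\psi_\tau\to k^3/3$ locally uniformly. For $|k|\ls\vartheta$ we have, uniformly in $\tau$,
\[ |a_\tau^{(n)}|\ls\jb k^{m-n},\qquad\psi_\tau'\asymp k^2,\qquad|\psi_\tau''|\asymp|k|,\qquad|\psi_\tau^{(n)}|\ls\jb k^{3-n}. \]
If $z\le-1$, or if $|k|\ge C\jb z^{1/2}$, the derivative of the phase is $\gtrsim k^2+\jb z$. Repeated integration by parts shows that these regions contribute $O(\jb z^{-n})$. It also shows that large $|k|$ contribute uniformly little, which proves \eqref{eq.J}. On each remaining dyadic piece $|k|\asymp2^l\ls\jb z^{1/2}$, $l\ge0$, van der Corput's lemma gives $O(2^{l(m-1/2)})$. Summing over $l$ proves the claim.

Now take $a(k)=k^2\hat W(k)^2/\jb k$. Polar coordinates in \eqref{eq.Phi} give
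\[ \Phi(\tau,x)=\frac{J_a(\tau,r)-J_a(\tau,-r)}{8\pi^2r}=\frac1{16\pi^3}\int_{\mathbb S^2}(\partial_rJ_a)(\tau,n\cdot x)\,dn . \]
For $r\le\tau/2$, the second formula shows that $\Phi$ and its derivatives decay faster than any power of $\tau$. For $r\ge\tau/2$, use the first formula, in which $J_a(\tau,-r)$ is negligible. The derivatives $\partial_r$ and $-\partial_\tau$ multiply $a$ by $-ik$ and $-ih(k)=-ik+O(k^3)$, respectively. A derivative falling on $1/r$ or $\hat x$ gains a factor $\tau^{-1}$. This proves (i), the case $\tau\le1$ being trivial.

Since $-\mc A''=z\mc A$, \eqref{eq.J} gives the convergence in (ii) in $C^1_{\rm loc}$. Uniformity for negative $z$ follows from the decay just proved. For (iii), choose $z_0>0$ such that $b$ and $b'$ are positive on $[-z_0,z_0]$. If $(r-\tau)/\vartheta\ge-z_0$, use the $C^1$ convergence and the mean value theorem. Otherwise use (ii) and $\sup_{z\le-z_0}|b|<b_0$, which follows from Lemma \ref{lem.airy} and $b(-\infty)=0$. \qed

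\section{Rigidity Lemmas}

\subsection{Proof of Lemma \ref{lem.liouville}}\label{sec.liouville}
By the growth bound, it suffices to show that $q$ is a polynomial. This is clear if $g=0$, so let $g>0$. Recall that $|M(\tau)|\ls\jb\tau^{-8/3}$. The symbol of the equation is
\[ m(\zeta)=\zeta^2-g^2\int_0^\infty M(\tau)(1-\e^{-\zeta\tau})\,d\tau,\qquad\Re\zeta\ge0 . \]
With $e=e_3$ we have $M(\tau)=-\int\xi_j^2\sin(\tau h_e)\,d\mu$ for some $j$. Hence, for $\Re\zeta>0$,
\[ \frac{m(\zeta)}\zeta=\zeta+g^2\int_0^\infty\frac{\zeta\,\nu(\omega)}{\omega^2+\zeta^2}\,d\omega, \]
where $\nu(\omega)\,d\omega$ is the image of the finite measure $\xi_j^2h_e^{-1}d\mu$ under $h_e$.

The radial derivative of $h_e$ is positive away from $0$, so $\nu$ is continuous on $(0,\infty)$. It is also positive. This remains true under the weaker hypothesis of Remark \ref{rem.zeros}, because $|\xi|$ ranges over a nondegenerate interval on each level set of $h_e$. Restricting to $e\cdot\xi\le0$, where $h_e\asymp|\xi|$ near $0$, gives $\nu(\omega)\gtrsim\omega^4$ for $\omega\le2$.

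Now $\Re(m/\zeta)$ is the sum of $\Re\zeta$ and a positive multiple of the Poisson integral of $\nu(|\cdot|)$. Hence $m$ has no zeros in the closed half-plane other than $0$, and $|m(\zeta)|\gtrsim|\zeta|^5$ for $|\zeta|\le1$. Moreover, $m-\zeta^2$ is bounded. On the imaginary axis, its first derivative is bounded and its second derivative is in $L^2$.

It follows that $\tilde S(\zeta)=\zeta^{15}(1+\zeta)^{-17}/m(\zeta)$ is holomorphic and $O(\jb\zeta^{-4})$ in the half-plane. For $l\le2$, the function $\zeta^l\tilde S$ and its first two derivatives are integrable on the imaginary axis. So $\tilde S$ is the Laplace transform of a $C^2$ function $S$ that vanishes for $\tau\le0$ and satisfies $|S|+|S'|+|S''|\ls\jb\tau^{-2}$.

By the growth bound and the equation, $\jb s^{-2}(|q|+|q''|)$ is integrable on $(-\infty,0]$. We may therefore convolve the equation with $S$, integrate by parts and use Fubini's theorem. The result is $S_0*q=0$ on $(-\infty,0]$, where $S_0$ has Laplace transform $\zeta^{15}(1+\zeta)^{-17}$. Applying $(1+\partial_s)^{17}$ gives $\partial_s^{15}q=0$. \qed

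\subsection{Proof of Lemma \ref{lem.rigid}}\label{sec.rigid}
Let $V\ge1$ bound the speeds in $\Omega$.

\medskip\noindent\emph{Step 1. Average speeds are at most $1$.}
Suppose that a path in $\Omega$ satisfies $X_s=us+o(|s|)$ as $|s|\to\infty$, with $|u|>1$. Rescaling \eqref{eq.nonrad} gives
\[ \iint\psi(\xi)\e^{i(sRh(\xi/R)-\xi\cdot X_{Rs}/R)}\,d\xi\,ds=0 . \]
For $R$ large and $|s|\ge1$, the $\xi$-gradient of the phase has length $\gtrsim|s|$. We may thus let $R\to\infty$. The limit is $2\pi\int\psi(\xi)\,\delta(|\xi|-u\cdot\xi)\,d\xi$, with $\delta$ the Dirac measure. This does not vanish for all $\psi$, a contradiction.

By Birkhoff's theorem, for any invariant probability measure on the compact set $\Omega$, almost every path has such an asymptotic velocity $u$. We have just seen that $|u|\le1$, so the mean velocity of the measure has length at most $1$. Limits of averages over long time intervals are invariant measures. Consequently, uniformly on $\Omega$,
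\begin{equation}\label{eq.mean}
|X_{t+s}-X_t|\le(1+o(1))|s|\qquad(|s|\to\infty).
\end{equation}

\medskip\noindent\emph{Step 2. Reduction to one dimension.}
For $\psi\in C_c^\infty(\R)$, let
\[ \varphi_\psi(s,y)=\frac1{2\pi}\int_\R\psi(k)\e^{i(sh(k)-ky)}\,dk . \]
In any orthonormal coordinates, write $Y=X^3$ and $w=X^1+iX^2$. We claim that
\begin{equation}\label{eq.1d}
\int_\R w_s^n\,\varphi_\psi(s,Y_s)\,ds=0,\qquad n\ge0,\quad\psi\in C_c^\infty(\R\setminus\{0\}).
\end{equation}
Let $\psi$ be supported in $(0,\infty)$, and write $\xi=(\xi',k)$. For small $\xi'$ we have $\partial_kh(\xi)\ge1+c$ on the support of $\psi$. By \eqref{eq.mean} and integration by parts in $k$, the function
\[ \xi'\mapsto\iint\psi(k)\e^{i(sh(\xi)-\xi\cdot X_s)}\,dk\,ds \]
is smooth near $0$. It vanishes there by \eqref{eq.nonrad}. Apply $(\partial_{\xi_1}\pm i\partial_{\xi_2})^n$ at $\xi'=0$. Positive powers of these operators annihilate smooth radial functions of $\xi'$ at the origin, so we obtain \eqref{eq.1d} for both $w$ and $\bar w$. Complex conjugation gives the case of negative $k$.

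\medskip\noindent\emph{Step 3. Bounded transverse motion.}
By Step 1, some path in $\Omega$ has an asymptotic velocity $u$. Let $Y$ be its component along any unit vector orthogonal to $u$, and put $Y^t_s=Y_{t+s}-Y_t=o(|s|)$. The function $\varphi_\psi(s,y)$ decays rapidly in $s$ for $|y|\le|s|/2$. This is uniform in $R\ge1$ if $h$ is replaced by $Rh(\cdot/R)$.

Hence $\psi\mapsto\int\varphi_\psi(s,Y^t_s)\,ds$ is a distribution on $\R$, and by \eqref{eq.1d} it is supported at $0$. Its value on $\psi(R\,\cdot)$ tends to $\psi(0)$ as $R\to\infty$, by rescaling and dominated convergence. So it contains no derivatives of the Dirac measure, and
\begin{equation}\label{eq.delta}
\int\varphi_\psi(s,Y^t_s)\,ds=\psi(0)\qquad\text{for all }t\in\R,\ \psi\in C_c^\infty(\R).
\end{equation}

We claim that $R(t)=\max\{|s|:|Y^t_s|\ge|s|/2\}$ is bounded. Suppose that $R_n=R(t_n)\to\infty$. A subsequence of $R_n^{-1}Y^{t_n}_{R_ns}$ converges locally uniformly to a function $y(s)$, which is $1$-Lipschitz by \eqref{eq.mean}. We have $y(0)=0$ and $|y(s)|\le|s|/2$ for $|s|\ge1$, with equality at $s=1$ or $s=-1$. Applying \eqref{eq.delta} to $\psi(R_n\,\cdot)$ and passing to the limit gives
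\[ \frac1{2\pi}\iint\psi(k)\e^{ik(s-y(s))}\,dk\,ds=\psi(0). \]
Thus the nondecreasing map $s\mapsto s-y(s)$ preserves Lebesgue measure. It fixes $0$, so $y\equiv0$, a contradiction.

Fix $\psi$ with $\psi(0)=1$. By the claim, $Q(t)=\int_\R\int_0^{Y^t_s}\varphi_\psi(s,y)\,dy\,ds$ is bounded, and
\[ Q'(t)=\int\varphi_\psi(s,Y^t_s)(\dot Y_{t+s}-\dot Y_t)\,ds . \]
With $\tilde\psi=\jb k\psi$ we have $\partial_s\varphi_\psi=-\partial_y\varphi_{\tilde\psi}$. Hence
\[ \varphi_\psi(s,Y^t_s)\dot Y_{t+s}=\frac d{ds}\int_0^{Y^t_s}\varphi_\psi(s,y)\,dy+\varphi_{\tilde\psi}(s,Y^t_s)-\varphi_{\tilde\psi}(s,0). \]
The right side has integral zero, by \eqref{eq.delta} and $\int\varphi_{\tilde\psi}(s,0)\,ds=1$. So $Q'=-\dot Y$, and $Y$ is bounded.

\medskip\noindent\emph{Step 4. Conclusion.}
Choose coordinates with $u\in\R e_3$. By Step 3, $w$ is bounded. After passing to a limit of time translates and shifting the origin, we may assume that $|w_0|=\sup|w|$. The identities \eqref{eq.1d} still hold.

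Let $q$ be a polynomial in $w$. We claim that
\begin{equation}\label{eq.repro}
q_t=\int_\R\mc K(t,s)q_s\,ds,
\end{equation}
where $\mc K$ is independent of $q$, continuous for $s\ne t$, and $O(\jb{t-s}^{-2})$. Let $\chi\in C_c^\infty(\R)$ equal $1$ near $\{h'\le2V\}$. Put $\tau=s-t$ and $c=(Y_s-Y_t)/\tau$. By \eqref{eq.1d},
\[ \int q_s\int\big(\chi(k/R)-\chi(k)\big)\big(h'(k)-\dot Y_t\big)\e^{i\tau(h(k)-ck)}\,dk\,ds=0 . \]
Split the amplitude into three terms,
\[ \chi(k/R)(h'-c)-\chi(k)(h'-c)+(c-\dot Y_t)\big(\chi(k/R)-\chi(k)\big). \]
In the first term, substitute $R^2\omega=h(k)-ck$. This is legitimate for large $R$, since the cutoff equals $1$ where the substitution is not injective. As a function of $\omega$, the cutoff tends to $\chi(\operatorname{sgn}(\omega)|\omega|^{1/2})$ in $C_c^\infty$, uniformly in $|c|\le V$. So this term is $2\pi$ times an approximate identity in $\tau$, and it contributes $2\pi q_t$ in the limit $R\to\infty$.

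The second $k$-integral is bounded. After one integration by parts it involves only $\chi'$, so it decays rapidly in $\tau$. In the third term, $|c-\dot Y_t|\ls\min\{1,|\tau|\}$. Integrate by parts in $k$ once if $|\tau|\le1$, and twice otherwise. The resulting integrals are $O(\jb\tau^{-2})$ uniformly in $R$, and they have absolutely convergent limits. This proves \eqref{eq.repro}.

If $w_0\ne0$, apply \eqref{eq.repro} to $q=((w+w_0)/2w_0)^n$. These functions are bounded by $1$ and converge pointwise to the indicator function of $\{s:w_s=w_0\}$. This indicator therefore satisfies \eqref{eq.repro}, so it is continuous, and $w\equiv w_0$. If $w_0=0$, the same conclusion is trivial.

The path thus lies on a line. Apply \eqref{eq.1d} with $n=1$, in new coordinates in which this line is the first axis. Then $Y\equiv0$, and \eqref{eq.1d} says that the Fourier transform of $s\mapsto X^1_s$ is supported at $0$. So $X^1$ is a polynomial. Since it is Lipschitz, the velocity is constant. \qed

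\end{document}
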